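\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cD{{\mathcal D}}
\def\cV{{\mathcal V}}
\def\st{{\mathsf t}}
\def\sA{{\mathsf A}}
\def\bx{{\mathbf x}}
\def\by{{\mathbf y}}
\def\bq{{\mathbf q}}
\def\pe{\preccurlyeq}
\def\la{\langle}
\def\ra{\rangle}
\def\Tr{\operatorname{Tr}}

\begin{document}

\title[Superdiffusion in the FPUT-$\beta$ chain with momentum exchange]{Sharp superdiffusion exponents and fractional diffusion equations for the FPUT-$\beta$ chain with momentum exchange}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a chain of oscillators with an even anharmonic potential, such as the Fermi--Pasta--Ulam--Tsingou $\beta$ chain, in equilibrium at zero tension. Two particles at distance $n$ exchange their momenta at rate $\gamma|n|^{-\theta}$, $2<\theta\le\infty$. The anharmonicity, the temperature and $\gamma>0$ are arbitrary and fixed. For $\theta\ge3$, which includes the usual nearest neighbor exchange, we prove that the Green--Kubo conductivity diverges with exponent exactly $\frac12$ and that the energy spreads with dynamical exponent $\frac32$. For $2<\theta<3$ we prove that the energy correlation converges to the solution of a fractional diffusion equation with exponent $\frac12\min\{\theta-1,\frac{\theta}{\theta-1}\}$ and an explicit coefficient.
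\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background : Harmonic chains}

Since the simulations of \cite{LLP1}, the thermal conductivity of Fermi--Pasta--Ulam--Tsingou (FPUT) chains has been believed to diverge as a power $\delta$ of the length or of the observation time. Most of the mathematical theory concerns a substitute for these chains, in which the springs are harmonic and a conservative noise plays the role of the nonlinearity. There $\delta=\frac12$ \cite{BBO}, and the energy follows a diffusion equation generated by $-(-\Delta)^{3/4}$ \cite{JKO,BGJ}. Suda \cite{Su} obtained a family of fractional diffusion equations from harmonic chains with long-range springs, and explained how the exponent is determined by the velocity and the damping rate of long waves. Current correlations of harmonic chains with long-range exchange of momenta are studied in \cite{ALMR}.

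These works use the fact that the second moments satisfy closed equations. Their motivation is the expectation that the same mechanism operates in anharmonic chains, where the equations form an infinite hierarchy.

\subsection{Anharmonic chains}

For an even potential at zero tension, nonlinear fluctuating hydrodynamics \cite{Sp} predicts $\delta=\frac12$, a heat mode with dynamical exponent $\frac32$, and sound modes which are diffusive up to possible logarithms. The prediction is the same with or without conservative noise. It is disputed: kinetic theory gives $\delta=\frac25$ for the FPUT-$\beta$ chain \cite{LS}, and the recent review \cite{LLP2} concludes from simulations of the deterministic chain in favor of $\frac25$.

With noise, the following is known. The upper bound $\delta\le\frac12$ goes back to \cite{BBO}. A lower bound with exponent $\frac14$ was proved in \cite{BG} for a related model with exponential interactions; see \cite{Be} for the problem for general potentials. In a model with two conservation laws, the harmonic scaling limit survives a quartic perturbation which vanishes fast enough with the scaling parameter \cite{BGJS}, and the exponents are conjectured there to persist at fixed anharmonicity. The scaling limits of \cite{GH,HO} also concern vanishing anharmonicity. Bounds on exponents under clustering assumptions on the dynamics are derived in \cite{Do}.

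In this paper the potential is a general even function and no parameter of the model is scaled. The noise only exchanges momenta, at rate $\gamma|n|^{-\theta}$ at distance $n$. By itself it damps a wave of wave number $q$ at a rate of order $|q|^b$, where $b=\min\{\theta-1,2\}$.

For $\theta\ge3$ we show that the Green--Kubo conductivity and viscosity at time scale $\lambda^{-1}$ satisfy
\[
\kappa(\lambda)=\lambda^{-\frac12+o(1)},\qquad \eta(\lambda)\le\lambda^{-o(1)},
\]
and that the energy at wave number $k$ relaxes in time $|k|^{-\frac32+o(1)}$ (Theorems \ref{thm1} and \ref{thm2}). Thus the exponents of \cite{Sp} are the correct ones for every $\gamma>0$, however small. For $2<\theta<3$ we obtain the full scaling limit $\partial_tW=-C_*(-\Delta)^{z_*/2}W$ of the energy correlation (Theorem \ref{thm3}). The table lists the dynamical exponents of the energy, with $\theta_*=\frac{3+\sqrt5}{2}$.

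\begin{table}[h]
\begin{tabular}{|c|c||c|c|c|}\hline
Potential & Noise & $b$ & Exponent & Result\\ \hline\hline
harmonic \cite{JKO} & local & $2$ & $3/2$ & scaling limit\\ \hline
vanishing quartic \cite{BGJS} & local & $2$ & $3/2$ & scaling limit\\ \hline
 & $2<\theta\le\theta_*$ & $\theta-1$ & $\theta-1$ & scaling limit\\ \cline{2-5}
even, fixed & $\theta_*\le\theta<3$ & $\theta-1$ & $\theta/(\theta-1)$ & scaling limit\\ \cline{2-5}
 & $3\le\theta\le\infty$ & $2$ & $3/2$ & exponent\\ \hline
\end{tabular}
\end{table}

For $\theta>\theta_*$ the energy is carried by the sound waves of the anharmonic chain rather than by the jumps. The exponent is then $1+\frac1b$, in agreement with the rules proposed in \cite{Su,PSSS}. As far as we know, neither the exact conductivity exponent nor a fractional diffusion equation of this kind has been obtained before for a one-dimensional FPUT chain of fixed anharmonicity. We prove nothing for $\gamma=0$, and for $\theta\ge3$ we do not identify the limiting profile.

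Our paper is organized as follows. Sections 2 and 3 contain the notations and the model. The results are stated in Section 4. Theorems \ref{thm1} and \ref{thm2} are proved in Section 5 and Theorem \ref{thm3} in Section 6. Some elementary inequalities are collected in Appendix A.

\section{Notations}

Let $\Z_N=\Z/N\Z$ and $\T_N=\frac{2\pi}{N}\Z\cap(-\pi,\pi]$, with addition modulo $2\pi$. We write $\int dq$ for $N^{-1}\sum_{q\in\T_N}$. For $F:\Z_N^m\to\mathbb C$ we set
\[
\widehat F(\bq):=\sum_{\bx}e^{-i\bq\cdot\bx}F(\bx),\qquad \|F\|^2:=\sum_\bx|F(\bx)|^2=\int|\widehat F|^2d\bq=:\|\widehat F\|^2 .
\]
The discrete gradient is $\nabla$, and $|\bq|:=\max_i|q_i|$. For a random variable, $\|\cdot\|$ is the $\mathbb L^2$ norm.

Throughout, $\lambda>0$ is small and $N\ge\lambda^{-1}$. We write $f\lesssim g$ if $f\le Cg$, and $f\asymp g$ if $f\lesssim g\lesssim f$. We write
\[
f\pe g\quad\text{if, for every $\epsilon>0$, $f\le\lambda^{-\epsilon}g$ for all sufficiently small $\lambda$,}
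\]
and $O_\pe(g)$ denotes a quantity whose modulus is $\pe g$. Constants and thresholds may depend on the model, and on the number and the kind of factors in the quantity considered. They never depend on $N$, on wave numbers, or on the functions $u$ and $w$ below.

\section{The dynamics}

\subsection{Deterministic dynamics}

We assume that $V:\R\to\R$ is smooth and even, that $V$ and all its derivatives grow at most polynomially, and that $\liminf_{r\to\infty}V'(r)>0$. The main example is $V(r)=\frac12r^2+\frac\beta4r^4$, $\beta>0$. Convexity is not required.

Denote by $r_x$ and $p_x$, $x\in\Z_N$, the stretches and the momenta. Put $\tau_x:=V'(r_x)$ and $e_x:=\frac12p_x^2+V(r_x)$. The Hamiltonian flow is generated by
\[
A:=\sum_x(p_{x+1}-p_x)\partial_{r_x}+(\tau_x-\tau_{x-1})\partial_{p_x}.
\]
It preserves the product measure $\mu\propto\prod_xe^{-e_x/T}dr_xdp_x$, whose expectation is denoted by $\E$. The sound speed $c$ and the specific heat $\chi$ are given by
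\[
c^2:=T/\E[r_0^2],\qquad \chi:=\operatorname{Var}(e_0)/T^2 .
\]

\subsection{Stochastic noise}

Fix $\gamma>0$ and $2<\theta\le\infty$. For $n\in\Z\setminus\{0\}$ let $\gamma_n:=\gamma|n|^{-\theta}$, which means $\gamma1_{\{|n|=1\}}$ if $\theta=\infty$. Let $\pi_{x,y}$ exchange $p_x$ and $p_y$. Our dynamics is generated by
\[
L:=A+S,\qquad S:=\frac12\sum_{x\in\Z_N}\sum_{n\ne0}\gamma_n(\pi_{x,x+n}-1).
\]
It conserves the total stretch, momentum and energy. On $\mathbb L^2(\mu)$ the operator $A$ is skew-adjoint, and $S$ is bounded, symmetric and nonpositive. Hence $P_t=e^{tL}$ is a contraction semigroup. The reflection $p\to-p$ interchanges $L$ and $L^*=-A+S$. We put
\[
\cD(f):=\frac14\sum_{x,n}\gamma_n\|\pi_{x,x+n}f-f\|^2,\qquad \|f\|_{1,\lambda}^2:=\lambda\|f\|^2+\cD(f),
\]
\[
R(q):=\sum_n\gamma_n(1-\cos nq),\qquad b:=\min\{\theta-1,2\},\qquad z:=1+\frac1b\in\Bigl[\frac32,2\Bigr).
\]
We have $R(q)\asymp|q|^b$, with an additional factor $\log(4/|q|)$ if $\theta=3$. If $\theta<3$, then $R(q)/|q|^b\to D:=\gamma\int_\R(1-\cos y)|y|^{-\theta}dy$ as $q\to0$.

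\subsection{Normal modes}

Rescaling $(r,p)$ by $\sqrt T$ and replacing $V$ by $V(\sqrt T\,\cdot)/T$ preserves $c$, $\chi$ and the form of $L$. So we take $T=1$ here and in all proofs. The two sound modes and the heat mode are the orthonormal variables
\[
\phi_\sigma(x):=\frac{cr_x-\sigma p_x}{\sqrt2}\quad(\sigma=\pm1),\qquad \phi_0(x):=\frac{e_x-\E e_x}{\sqrt\chi}.
\]
We call $\alpha\in\{-1,0,1\}$ the species. We have $A\phi_\alpha(x)=j_\alpha(x-1)-j_\alpha(x)$, where
\[
j_\sigma(x)=(\sigma\tau_x-cp_{x+1})/\sqrt2,\qquad j_0(x)=-p_{x+1}\tau_x/\sqrt\chi .
\]

For small $\xi\in\R^3$ let $\psi(\xi):=\log\E e^{\xi\cdot\phi(0)}$, and let $\xi(\cdot)$ be the local inverse of the gradient of $\psi$. A small profile $\rho:\Z_N\to\R^3$ defines the local Gibbs density
\[
D_\rho:=\prod_x\exp\{\xi(\rho(x))\cdot\phi(x)-\psi(\xi(\rho(x)))\},\qquad \E_\rho[f]:=\E[D_\rho f],
\]
for which $\E_\rho\phi(x)=\rho(x)$. For a constant profile,
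\[
\E_\rho j_\alpha=\alpha c\rho_\alpha+\frac12\sum_{\beta,\beta'}G^\alpha_{\beta\beta'}\rho_\beta\rho_{\beta'}+O(|\rho|^3),
\]
and the only entries of the symmetric matrices $G^\alpha$ which can be nonzero are
\begin{equation}\label{coupling}
G^\sigma_{\sigma'0}=G^\sigma_{0\sigma'},\qquad G^0_{\sigma\sigma}=\sigma g,\quad g:=c/\sqrt\chi\qquad(\sigma,\sigma'=\pm1).
\end{equation}
Indeed, $\E_\rho\tau_x=c^2\E_\rho r_x+O(|\rho|^2)$ gives the linear terms and $G^0$. The map $(r,p)\to(-r,-p)$ changes the signs of $\phi_{\pm1}$ and $j_{\pm1}$ and fixes $\phi_0$, which gives the form of $G^\sigma$.

\section{Main Results : Superdiffusive behavior of the energy}

\subsection{Short-range exchange : sharp exponents}

The Hamiltonian energy current and the non-conserved part of the stress are
\[
\cJ:=-N^{-\frac12}\sum_xp_{x+1}\tau_x,\qquad \cK:=N^{-\frac12}\sum_x(\tau_x-c^2r_x).
\]
Their Green--Kubo integrals are
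\[
\kappa_N(\lambda):=\int_0^\infty e^{-\lambda t}\,\E[\cJ P_t\cJ]\,dt,\qquad \eta_N(\lambda):=\int_0^\infty e^{-\lambda t}\,\E[\cK P_t\cK]\,dt .
\]
For $\theta>3$ these are the conductivity and the viscosity, up to normalization and a finite constant contributed by the noise. Our bounds are uniform in $N$, so one may let $N\to\infty$ first.

\begin{theorem}\label{thm1}
Suppose that $3\le\theta\le\infty$. There exists $C<\infty$ such that for every $\epsilon>0$, all sufficiently small $\lambda$ and all $N\ge\lambda^{-1}$,
\[
\lambda^{-\frac12+\epsilon}\le\kappa_N(\lambda)\le C\lambda^{-\frac12},\qquad 0\le\eta_N(\lambda)\le\lambda^{-\epsilon}.
\]
\end{theorem}

For $k\in\T_N$ define the normalized energy mode and its correlation by
\[
\mathcal E_k:=N^{-\frac12}\sum_xe^{-ikx}\frac{e_x-\E e_x}{T\sqrt\chi},\qquad C_N(k,t):=\E[\mathcal E_kP_t\mathcal E_{-k}].
\]

\begin{theorem}\label{thm2}
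Suppose that $3\le\theta\le\infty$, and let $\bar C:=\lambda\int_0^\infty e^{-\lambda t}C_N(k,t)dt$. For every $\epsilon>0$, all sufficiently small $\lambda$, all $N\ge\lambda^{-1}$ and all $k\in\T_N\setminus\{0\}$,
\[
|\bar C-1|^2\le\lambda^{-\epsilon}\,\frac{|k|^{3/2}}{\lambda},\qquad |\bar C|^2\le\lambda^{-\epsilon}\,\frac{\lambda}{|k|^{3/2}} .
\]
\end{theorem}

Thus, on the time scale $|k|^{-a}$, the averaged correlation tends to $1$ if $a<\frac32$ and to $0$ if $a>\frac32$.

\begin{remark}
We do not expect Theorem \ref{thm1} to hold in general with constants in place of $\lambda^{\pm\epsilon}$. The cubic term of the sound current is marginal and may produce logarithmic corrections, as noted in \cite{Sp}.
\end{remark}

\subsection{Long-range exchange : fractional diffusion equations}

For $2<\theta<3$ define
\[
\nu(k):=C_1|k|^b+C_2|k|^z,\qquad C_1:=\frac{D}{2\chi},\qquad C_2:=\frac{c^{z}}{2b\chi D^{1/b}\cos\frac{\pi}{2b}} .
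\]
Let $z_*:=\min\{b,z\}$. Let $C_*$ be $C_1$, $C_1+C_2$ or $C_2$ according as $\theta<\theta_*$, $\theta=\theta_*$ or $\theta>\theta_*$.

\begin{theorem}\label{thm3}
Suppose that $2<\theta<3$. As $k\to0$, uniformly in $N\ge k^{-2}$ with $k\in\T_N$,
\begin{equation}\label{eigen}
\sup_{t\ge0}\|P_t\mathcal E_k-e^{-\nu(k)t}\mathcal E_k\|\to0 .
\end{equation}
Consequently, for the stationary process, any $t>0$ and any $J\in C_0^\infty(\R)$,
\[
\lim_{\varepsilon\to0}\varlimsup_{N\to\infty}\Bigl|\sum_{|x|<N/2}J(\varepsilon x)\frac{\operatorname{Cov}(e_x(t\varepsilon^{-z_*}),e_0(0))}{\chi T^2}-\int_\R J(y)W(y,t)dy\Bigr|=0,
\]
where $W$ is the fundamental solution of $\partial_tW=-C_*(-\Delta)^{z_*/2}W$.
\end{theorem}

\begin{remark}
The potential enters only through $c$ and $\chi$. Since \eqref{eigen} holds in $\mathbb L^2$, it also describes the mean of the energy fluctuation field for all initial laws whose densities are bounded in $\mathbb L^2(\mu)$.
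\end{remark}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

Until the end of Section \ref{sec:apriori}, $\theta\in(2,\infty]$ is arbitrary.

\subsection{Overview of the proof}

As in the resolvent method of \cite{LQSY}, we study the components of fixed degree of a solution of the resolvent equation. We call $u\in\mathbb L^2(\mu)$ \emph{admissible} if
\begin{equation}\label{adm}
\|u\|_{1,\lambda}\le1,\qquad |\E[uAF]|\le2\|F\|_{1,\lambda}+|\E[\cJ F]|
\end{equation}
for all smooth $F$ which grow polynomially together with their derivatives. If $(\lambda-L)u=f$, then
\begin{equation}\label{weak}
\|u\|_{1,\lambda}^2=\operatorname{Re}\E[\bar uf],\qquad \E[u(\lambda-S+A)F]=\E[fF].
\end{equation}
Hence the following functions are admissible:
\begin{equation}\label{examples}
u=\sqrt\lambda(\lambda-L)^{-1}f\quad(\|f\|\le1),\qquad u=(1+\kappa_N(\lambda))^{-\frac12}(\lambda-L)^{-1}\cJ .
\end{equation}

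We fix an admissible $u$ and proceed in three stages.

First, the noise makes the correlations of $u$ with local observables regular in the positions of the momenta. We transfer this regularity to the stretches by an argument modeled on Korn's inequality. Then we replace every local observable by its local Gibbs mean (Sections \ref{sec:reg} and \ref{sec:repl}). This is a form of the second order Boltzmann--Gibbs principle of \cite{GJ} which holds in the presence of any number of other factors. That momentum exchange and the Hamiltonian together force the Gibbs property goes back to \cite{FFL}.

Second, we show that the correlations $v_m$ of $u$ with $m$ conserved fields satisfy the hierarchy of the quadratic Euler equations, up to controlled errors (Section \ref{sec:hier}).

Third, we estimate all levels of the hierarchy together (Section \ref{sec:apriori}). We use a weight which measures the distance from resonance, in the spirit of Bourgain's spaces \cite{Bo}. If all the $v_m$ are bounded by $\lambda^{-s}$ in this norm, the hierarchy improves the bound to $\lambda^{-sz/2}$. Since $z<2$, the best exponent is $s=0$. This says that the anharmonicity damps sound at a rate of at most $q^{2-o(1)}$, and the theorems follow from the first two levels.

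\subsection{Regularity of correlation functions}\label{sec:reg}

Functions of one stretch are always smooth and polynomially bounded together with all derivatives. Functions of one momentum are polynomials. We write $\partial_x:=\partial_{r_x}$.

We need to allow several momentum factors at the same position. For a centered polynomial $h$ and $y\in\Z_N$ we introduce a formal symbol $[h]_y$, linear in $h$. All symbols commute. For general $h$ we put $\la h\ra_y:=\E h+[h-\E h]_y$. An \emph{expression} is a polynomial in the symbols whose coefficients are functions of $r$. We evaluate expressions by the linear map
\[
U\bigl(F(r)[h_1]_{y_1}\cdots[h_n]_{y_n}\bigr):=\operatorname*{mean}_{\by'}\ \E\bigl[uF(r)h_1(p_{y_1'})\cdots h_n(p_{y_n'})\bigr],
\]
where $\by'$ runs over the vectors with distinct entries such that $y_j'-y_j\in\{0,\dots,n\}$. Note that $[p]_y^2$ differs from $\la p^2\ra_y$, since it stands for two different momenta near $y$. Put
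\[
\vartheta:=p^2-1,\qquad \Theta_y:=1+[\vartheta]_y-[p]_y^2,\qquad \st_y:=\tau_y-\Theta_y\partial_y .
\]
The operators $\st_y$ act on expressions, and they commute with each other and with the symbols. They represent the local tension, and $\Theta_y$ represents the local temperature.

A \emph{monomial} is a family of expressions
\[
X=X(\bx,\by)=\prod_if_i(r_{x_i})\prod_j[h_j]_{y_j},
\]
where the centered functions $f_i,h_j$ are fixed, the $x_i$ are distinct and the $y_j$ are arbitrary. If the $y_j$ are also distinct, $X^\circ$ denotes the function obtained by replacing $[h_j]_{y_j}$ by $h_j(p_{y_j})$. A \emph{word} is a family $\st_{z_1}\cdots\st_{z_s}X$. We call the positions $y_j$ and $z_j$ \emph{mobile}.

For a number depending on positions, $F\approx0$ means $\|F\|\pe1$, where the norm is the $\ell^2$ norm in all positions. For expressions, $X\approx X'$ means $U(X-X')\approx0$. Such relations remain true when the positions are restricted to a subset, for example to a diagonal.

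\begin{lemma}\label{lem:basic}
For every word $W$, and the position $y_j$ of any symbol in its monomial,
\begin{equation}\label{preg}
\|U(W)\|\lesssim\lambda^{-\frac12},\qquad \sum_n\gamma_n\bigl\|U(W)|_{y_j\to y_j+n}-U(W)\bigr\|^2\lesssim1 .
\end{equation}
For every monomial $X$, on the set where the $y_j$ are distinct,
\begin{equation}\label{eval}
U(X)\approx\E[uX^\circ],\qquad \E[uAX^\circ]\approx0 .
\end{equation}
\end{lemma}

\begin{proof}
Two members of the family $X^\circ$ are orthogonal unless they involve the same variables. Hence $\sum_{\bx,\by}|\E[fX^\circ]|^2\lesssim\|f\|^2$ for all $f$. The choice $f=u$ gives the first bound for monomials. The choice $f=\pi_{x,x+n}u-u$ gives
\[
\sum_n\gamma_n\sum_{\bx,\by}\bigl|\E[u(\pi_{y_j,y_j+n}X^\circ-X^\circ)]\bigr|^2\lesssim\cD(u)\le1 .
\]
Two vectors with distinct entries at bounded distance are joined by boundedly many nearest neighbor exchanges. This proves $U(X)\approx\E[uX^\circ]$. Given $\by$ and $n$, there is $\by'$ at bounded distance from $\by$ whose entries are distinct both before and after $n$ is added to $y_j'$. This proves the second bound in \eqref{preg} for monomials.

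Let $\partial_z^*=\tau_z-\partial_z$ be the adjoint of $\partial_z$. Then $\st_z=\partial_z^*-(\Theta_z-1)\partial_z$. The first part produces a centered function of $r_z$, and the second part produces a symbol at $z$. So a word is a finite linear combination of monomials in which each of its positions still occurs. The coefficients depend only on the coincidences among the $x_i$ and the $z_j$. Thus \eqref{preg} extends to words.

Finally let $F=\sum w(\bx,\by)X^\circ$. Then $\|F\|\lesssim\|w\|$. Also $\cD(F)\lesssim\|w\|^2$, because $\pi_{x,y}$ changes only the terms with some $y_j\in\{x,y\}$. Now \eqref{adm} and duality give $\E[uAX^\circ]\approx0$.
\end{proof}

Next we write the relation $\E[uAX^\circ]\approx0$ in terms of expressions. We have
\[
A=\sum_x(\partial^*_{p_{x+1}}-\partial^*_{p_x})\partial_{r_x}+(\partial^*_{r_x}-\partial^*_{r_{x-1}})\partial_{p_x}.
\]
Hence $AX^\circ$ is a combination of products of centered functions, each of which has a factor within distance one of every position of $X$. By \eqref{eval} we may therefore replace in $AX^\circ$ each one-site polynomial $h(p_y)$ by $\la h\ra_y$. Let $X^{(j)}$ be $X$ without its $j$-th symbol. We obtain, for distinct $y_j$,
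\begin{align*}
0\approx{}&\sum_i([p]_{x_i+1}-[p]_{x_i})\partial_{x_i}X\\
&+\sum_j\Bigl\{\la h_j'\ra_{y_j}(\tau_{y_j}-\tau_{y_j-1})-\bigl(\la ph_j\ra_{y_j}-[p]_{y_j}[h_j]_{y_j}\bigr)(\partial_{y_j}-\partial_{y_j-1})\Bigr\}X^{(j)} .
\end{align*}
The first sum is $\approx0$ by \eqref{preg}. In the second we insert $\tau_y=\st_y+\Theta_y\partial_y$, and we replace $\Theta_{y_j-1}$ by $\Theta_{y_j}$, again by \eqref{preg}. This gives, for distinct $y_j$,
\begin{equation}\label{star}
\sum_j\Bigl\{\la h_j'\ra_{y_j}(\st_{y_j}-\st_{y_j-1})+B_{h_j}(y_j)(\partial_{y_j}-\partial_{y_j-1})\Bigr\}X^{(j)}\approx0,
\end{equation}
where
\[
B_h(y):=\la h'\ra_y\Theta_y-\la ph\ra_y+[p]_y[h]_y .
\]
Note that $B_p=0$. Also $B_h$ has no constant term, because $\E h'=\E[ph]$.

\begin{lemma}\label{lem:korn}
For every word $W$ and every mobile position $y$, we have $\nabla_yU(W)\approx0$.
\end{lemma}

\begin{proof}
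By \eqref{preg}, and since the $\st_z$ commute and words are combinations of monomials, it suffices to treat $\nabla_zU(\st_zX')$ for monomials $X'$. Let $s_0$ be the infimum of the $s\ge0$ such that $\|\nabla_zU(\st_zX')\|\pe\lambda^{-s}$ for \emph{every} monomial $X'$. Then $s_0\le\frac12$. Put $\Lambda=\lambda^{-s_0}$.

We say that a position is \emph{tied} on a set if it is within bounded distance of another position there. Apply \eqref{agmon} in the position of a symbol of $X'$ and use \eqref{preg}. We get
\begin{equation}\label{tied}
\|\nabla_zU(\st_zX')\|_{\ell^2(\Sigma)}\pe\Lambda^{\frac12}\quad\text{if a symbol of $X'$ is tied on $\Sigma$.}
\end{equation}

By linearity we may assume that all $h_j$ are Hermite polynomials. Let $X=[p]_{y_1}X'$ and $I:=\{j:h_j=p\}$. For $j\in I$ put $W_j:=U(\st_{y_j}X^{(j)})$. We claim that
\begin{equation}\label{symgrad}
\Bigl\|\sum_{j\in I}\bigl(W_j-W_j|_{y_j\to y_j-1}\bigr)\Bigr\|\pe\Lambda^{\frac12}.
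\end{equation}
Consider first the set where the $y_j$ are distinct and, for $j\notin I$, neither $y_j$ nor $y_j-1$ is one of the $x_i$. There the terms of \eqref{star} containing $B$ vanish. For $j\notin I$ we have $\la h_j'\ra_{y_j}=[h_j']_{y_j}$, which is a tied symbol. So \eqref{star} and \eqref{tied} give the claim on this set. On the complement, every term of \eqref{symgrad} contains a tied symbol, and \eqref{tied} applies directly.

Now take the Fourier transform in $(y_j)_{j\in I}$. Distinguishing whether or not $|q_1|$ is the largest of the $|q_j|$, we see that
\[
|q_1||\widehat W_1|\lesssim\Bigl|\sum_{j\in I}(1-e^{-iq_j})\widehat W_j\Bigr|+\sum_{j,l\in I,\,l\ne j}|q_l||\widehat W_j| .
\]
The last sum has norm $\lesssim1$ by \eqref{preg}. Hence $\|\nabla_zU(\st_zX')\|\pe\Lambda^{1/2}$ for every $X'$. This gives $s_0\le s_0/2$, so $s_0=0$.
\end{proof}

Lemma \ref{lem:korn} and the two-dimensional inequality \eqref{sob} give the following rule.
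\begin{equation}\label{rule}
\begin{gathered}
\text{A word is $\approx0$ on any set where two of its mobile positions}\\
\text{are determined by the remaining positions.}
\end{gathered}
\end{equation}

\subsection{Replacement by the conserved fields}\label{sec:repl}

The one-site law under $\E_\rho$ is proportional to
\[
\exp\bigl\{-\bigl(V(r)-\bar\tau r+\tfrac12(p-\bar p)^2\bigr)/\bar T\bigr\}.
\]
We denote means in this law by a bar. The three means $\bar\tau$, $\bar p$ and $\bar\vartheta=\bar T+\bar p^2-1$ are local coordinates for $\rho$ near $0$. Let $\Phi_\alpha(x)$ be the second order Taylor polynomial of $\rho_\alpha$ in these coordinates, evaluated at the commuting operators $(\st_x,[p]_x,[\vartheta]_x)$. Polynomials in these operators are applied to the expression $1$. We define
\[
v_m(\alpha_1,x_1;\dots;\alpha_m,x_m):=U\bigl(\Phi_{\alpha_1}(x_1)\cdots\Phi_{\alpha_m}(x_m)\bigr).
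\]
This is a symmetric function of $m$ \emph{arguments} $(\alpha_i,x_i)$. Norms of $v_m$ include the sum over species. We introduce the weights
\[
\Gamma_2:=\lambda+\sum_iq_i^2,\qquad \Gamma:=\lambda+\sum_i|q_i|^b\gtrsim\Gamma_2 .
\]
By Lemmas \ref{lem:basic} and \ref{lem:korn},
\begin{equation}\label{H1}
\|\Gamma_2^{\frac12}\widehat v_m\|\pe1 .
\end{equation}

\begin{lemma}\label{lem:BG}
Let $X$ be a monomial with $s$ factors and let $n>s$. Let $\bar X$ be the Taylor polynomial of order $n$ at $0$ of the function $\rho\mapsto\E_\rho[X^\circ]$ of the profile. Then
\[
\E[uX^\circ]\approx U(\bar X(\Phi)).
\]
\end{lemma}

\begin{proof}
We first show that $B_h(y)W\approx0$ for every word $W$. It suffices to take a monomial $W=X'$, with positions $\bx,\by$. We apply \eqref{star} to $r_y[h]_yX'$ on the following set: the entries of $(y,\by)$ are at distance at least two from each other and from the $x_i$. The terms containing $\st$ are $\approx0$ by Lemma \ref{lem:korn}, and the only other term is $B_h(y)X'$. Any position vector is brought into this set by bounded displacements of $y$ and $\by$. These are harmless by \eqref{preg}.

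Thus, in front of any word,
\begin{equation}\label{steinp}
[ph-h']_y\approx[p]_y[h]_y+(\Theta_y-1)\la h'\ra_y .
\end{equation}
The map $h\mapsto ph-h'$ takes each Hermite polynomial to the next one. So induction shows that every symbol $[h]_y$ can be replaced by a polynomial in $[p]_y$ and $[\vartheta]_y$.

For a centered function $f$ of one stretch let $f_1(r):=e^{V(r)}\int_r^\infty fe^{-V}$. It solves Stein's equation $V'f_1-f_1'=f$. By our assumptions on $V$, it grows at most polynomially, and by the equation so do its derivatives. If $Y$ does not depend on $r_x$, we have the exact identity
\begin{equation}\label{steinr}
f(r_x)Y=\st_x\bigl(f_1(r_x)Y\bigr)+(\Theta_x-1)f_1'(r_x)Y .
\end{equation}
Split $f_1$ and $f_1'$ into their means and their centered parts, and repeat twice. This writes $f(r_x)Y$ as a polynomial in $(\st_x,[p]_x,[\vartheta]_x)$ applied to $Y$, plus terms with at least three mobile factors at $x$. The latter are $\approx0$ by \eqref{rule}, also in the presence of further mobile factors.

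By integration by parts, the local Gibbs means satisfy the same recursions:
\[
\overline{ph-h'}=\bar p\,\bar h+(\bar T-1)\overline{h'},\qquad \bar f=\bar\tau\,\overline{f_1}+(\bar T-1)\overline{f_1'} .
\]
Hence the polynomial obtained for each factor of $X$ agrees to second order with the mean of that factor, as a function of $(\bar\tau,\bar p,\bar\vartheta)$. We replace the factors one after another. Since $\E_\rho[X^\circ]$ is the product of their means, the result differs from $\bar X(\Phi)$ by terms with at least one mobile factor at each of the $s$ positions and at least $s+2$ mobile factors in total. These are $\approx0$ by \eqref{rule}.
\end{proof}

We record that $\bar p=(\rho_{-1}-\rho_1)/\sqrt2$ and $\bar\vartheta=\rho_0/\sqrt\chi+O(|\rho|^2)$. Therefore, in front of any word,
\begin{equation}\label{ptheta}
[p]_x=\frac{\Phi_{-1}(x)-\Phi_1(x)}{\sqrt2},\qquad [\vartheta]_x\approx\frac{\Phi_0(x)}{\sqrt\chi}+\bigl(\text{a quadratic form in }\Phi(x)\bigr).
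\end{equation}

\subsection{The hierarchy for the conserved fields}\label{sec:hier}

Fix $m\ge1$ and species $\alpha_1,\dots,\alpha_m$. Our test functions are derivatives of local Gibbs densities. For $w:\Z_N^m\to\mathbb C$ put
\[
I(w):=\sum_\bx w(\bx)\frac{\partial^mD_\zeta}{\partial\zeta_{\alpha_1}(x_1)\cdots\partial\zeta_{\alpha_m}(x_m)}\Big|_{\zeta=0}.
\]
Define the frequency $\omega:=c\sum_i\alpha_iq_i$, and define $(\sA v)_m$ by
\begin{equation}\label{defA}
\begin{aligned}
i\,\widehat{(\sA v)}_m:={}&\omega\,\widehat v_m+\frac12\sum_jq_j\sum_{\beta,\beta'}G^{\alpha_j}_{\beta\beta'}\int\widehat v_{m+1}\,dq'\\
&+\sum_{j<l}(q_j+q_l)\sum_\beta G^\beta_{\alpha_j\alpha_l}\,\widehat v_{m-1}.
\end{aligned}
\end{equation}
In $\widehat v_{m+1}$ the argument $(\alpha_j,q_j)$ is \emph{split} into $(\beta,q')$ and $(\beta',q_j-q')$. In $\widehat v_{m-1}$ the arguments $j$ and $l$ are \emph{merged} into $(\beta,q_j+q_l)$.

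\begin{proposition}\label{prop:hier}
We have $\|I(w)\|\lesssim\|w\|$, $\|I(w)\|_{1,\lambda}\pe\|\Gamma^{1/2}\widehat w\|$, and
\begin{equation}\label{hier}
\Bigl|\E[uAI(w)]-\sum_\bx w(\bx)(\sA v)_m(\bx)\Bigr|\pe\|\Gamma_2^{\frac12}\widehat w\| .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: norms.} The density $D_\zeta$ is a product of one-site densities, and all derivatives of these in $\zeta$ are centered. This gives $\|I(w)\|\lesssim\|w\|$.

In $(\pi_{x,y}-1)I(w)$, fix the set of arguments which lie in $\{x,y\}$ and the positions of the others. Since $\pi_{x,y}D_\zeta=D_\zeta$ when $\zeta(x)=\zeta(y)$, the corresponding contribution vanishes if $w$ does not depend on how these arguments are distributed between $x$ and $y$. So it involves only differences of $w$, and
\[
\|(\pi_{x,y}-1)I(w)\|^2\lesssim\sum_j\sum_{\bx:\,x_j=x}\bigl|w|_{x_j\to y}-w\bigr|^2 .
\]
Thus $\cD(I(w))\lesssim\sum_j\|R(q_j)^{1/2}\widehat w\|^2\pe\|\Gamma^{1/2}\widehat w\|^2$.

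\emph{Step 2: replacement.} Write $\xi_x=\xi(\zeta(x))$. Then
\[
AD_\zeta=D_\zeta\sum_x(\xi_{x+1}-\xi_x)\cdot j(x).
\]
Taking the expectation we obtain
\begin{equation}\label{stat}
\sum_x(\xi_{x+1}-\xi_x)\cdot\E_\zeta j(x)=0\quad\text{for every small profile.}
\end{equation}
So we may replace $j(x)$ by $j(x)-\E_\zeta j(x)$ in $AD_\zeta$. After this, the factor belonging to the sites $x,x+1$ also has centered derivatives in $\zeta$. The factor $\xi_{x+1}-\xi_x$ produces a difference of two values of $w$ at bounded distance. Hence $AI(w)$ is a finite sum of terms $\sum w'X^\circ$ with $\|w'\|\lesssim\|\nabla w\|$.

By Lemma \ref{lem:BG}, up to $O_\pe(\|\nabla w\|)$, the number $\E[uAI(w)]$ is therefore obtained as follows. Expand $\E_\rho[AD_\zeta]$ to order $m$ in $\zeta$ and to a fixed large order in $\rho$. Pair the derivatives in $\zeta$ with $w$, and replace each product of $n$ factors $\rho$ by $v_n$.

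\emph{Step 3: the generating function.} Write $\xi'_x=\xi(\rho(x))$, and let $\bar\jmath(x)$ be the mean of $j(x)$ in the local Gibbs measure with parameters $\xi+\xi'$. Then
\[
\E_\rho[AD_\zeta]=\cV(\zeta,\rho)\exp\sum_x\Psi(\zeta(x),\rho(x)),\qquad \Psi:=\psi(\xi+\xi')-\psi(\xi)-\psi(\xi'),
\]
where
\begin{equation}\label{twoforms}
\cV(\zeta,\rho):=\sum_x(\xi_{x+1}-\xi_x)\cdot\bar\jmath(x)=-\sum_x(\xi'_{x+1}-\xi'_x)\cdot\bar\jmath(x).
\end{equation}
The second form follows from \eqref{stat} for the parameters $\xi+\xi'$. Thus $\cV$ is antisymmetric, and it vanishes if $\zeta=0$ or $\rho=0$.

The function $\Psi$ is symmetric and vanishes if $\rho=0$. Its part linear in $\rho$ is exactly $\zeta\cdot\rho$. Hence
\begin{equation}\label{Psi}
\Psi=\zeta\cdot\rho+O(|\zeta|^2|\rho|^2).
\end{equation}

\emph{Step 4: estimate of the terms.} Each term of the expansion is the product of one homogeneous part of $\cV$, called the active factor, and of some homogeneous parts of $\sum_x\Psi$. It gives a bilinear form in $w$ and some $v_n$, with one summation site for each factor. Arguments belonging to the same factor $\Psi$ coincide, and those of the active factor lie in $\{x,x+1\}$. Every factor contains arguments of both $w$ and $v_n$.

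By the first form in \eqref{twoforms}, the term contains a difference of $w$. So, with an error $O(\|\nabla w\|\|\nabla v_n\|)$, we may replace $v_n(x_1,\dots,x_d,\cdot)$ by the mean over $l$ of $v_n(x_l,\dots,x_l,\cdot)$, where $x_1,\dots,x_d$ are its active arguments. By the second form, the term now contains the difference $v_n(x+1,\dots,x+1,\cdot)-v_n(x,\dots,x,\cdot)$. So, with the same error, we may move all active arguments of $w$ to $x$. What remains is a constant multiple of
\begin{equation}\label{term}
\sum\Tr w\ \nabla_x\Tr v_n .
\end{equation}
Here $\Tr$ is the restriction to the diagonal on which the arguments of each factor coincide.

Let $a$ and $a'$ be the codimensions of these diagonals for $w$ and for $v_n$. We use \eqref{H1} in each of the following cases.
\begin{itemize}
\item If $a\ge2$, then \eqref{sob} bounds \eqref{term} by $\|\Tr w\|\|\nabla v_n\|\pe\|\Gamma_2^{1/2}\widehat w\|$.
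\item If $a'\ge2$, we sum by parts and get $\|\nabla w\|\|\Tr v_n\|\pe\|\nabla w\|$.
\item If $a=a'=1$, we put half a derivative on each trace and use \eqref{trace}. The bound is again $\pe\|\Gamma_2^{1/2}\widehat w\|$.
\end{itemize}

In the remaining cases $(a,a')=(0,0),(0,1),(1,0)$, all factors $\Psi$ equal $\zeta\cdot\rho$, by \eqref{Psi}. The active factor has degrees $(1,1)$, $(1,2)$ or $(2,1)$ in $(\zeta,\rho)$. The part of $\cV$ linear in $\zeta$ is $\sum_x(\zeta(x+1)-\zeta(x))\cdot\E_\rho j(x)$, and $\cV$ is antisymmetric. So these three factors are, up to errors already considered,
\[
\sum\alpha c\,\nabla\zeta_\alpha\,\rho_\alpha,\qquad \frac12\sum G^\alpha_{\beta\beta'}\nabla\zeta_\alpha\,\rho_\beta\rho_{\beta'},\qquad -\frac12\sum G^\beta_{\alpha\alpha'}\nabla\rho_\beta\,\zeta_\alpha\zeta_{\alpha'} .
\]
Replacing the symbol of the lattice gradient by $iq$ costs $O(\|\nabla w\|\|\nabla v_n\|)$. This gives the three terms of \eqref{defA}.
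\end{proof}

We also need the last term of \eqref{adm}. We have $\E_\zeta\cJ=-N^{-1/2}\sum_x\bar p(\zeta(x+1))\bar\tau(\zeta(x))$. Hence $\E[\cJ I(w)]=0$ for $m=1$, and $|\E[\cJ I(w)]|\pe\|\Gamma_2^{1/2}\widehat w\|$ for $m\ge3$ by \eqref{sob}. For $m=2$,
\begin{equation}\label{source}
\E[\cJ I(w)]=\sqrt\chi\,G^0_{\alpha_1\alpha_2}N^{-\frac12}\sum_xw(x,x)+O(\|\nabla w\|).
\end{equation}
Call a point \emph{exceptional} if $m=2$, $\alpha_1=\alpha_2$ and $q_1+q_2=0$. Then \eqref{adm}, Proposition \ref{prop:hier} and duality show that, off the exceptional points,
\begin{equation}\label{fock}
\omega\,\widehat v_m+T_1+T_2+T_3+T_4=E_m,\qquad \|\Gamma^{-\frac12}E_m\|\pe1 .
\end{equation}
By \eqref{coupling}, the splitting and merging terms of \eqref{defA} are of four kinds:
\begin{itemize}
\item[$T_1$:] a sound argument splits into a sound argument and a heat argument;
\item[$T_2$:] a heat argument splits into two sound arguments of the same species;
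\item[$T_3$:] a sound argument and a heat argument merge into a sound argument;
\item[$T_4$:] two sound arguments of the same species merge into a heat argument.
\end{itemize}
In $T_1$ and $T_3$ the two arguments have different velocities, so \eqref{transv} applies. In $T_2$ and $T_4$ the frequencies of the two points differ by $\pm ck$, where $k$ is the wave number of the heat argument, provided that no reduction modulo $2\pi$ occurs.

\subsection{A priori estimate for the hierarchy}\label{sec:apriori}

When we estimate a term $T_i$, primes denote quantities at the split or merged point. For a merging term we first integrate over the relative wave number of the pair, with the merged point fixed. We call the set of these relative wave numbers the \emph{fiber}.

\begin{lemma}\label{lem:Gamma}
For every $m$ we have $\|\Gamma^{1/2}\widehat v_m\|\pe1$.
\end{lemma}

\begin{proof}
In view of \eqref{H1}, it suffices to prove $\|\widehat v_m\|\pe Q^{-b/2}$ on the region $Q\le|q_1|=|\bq|<2Q$, for dyadic $Q\in[\lambda,1]$.

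On this region each integral $\int\widehat v_{m+1}dq'$ has norm $\pe Q^{-1/2}$, by \eqref{trace} and \eqref{H1}. Each merging term has norm $\pe Q^{1/2}$, because its fiber has measure $\lesssim Q$. Hence \eqref{fock} gives $\|\omega\widehat v_m\|\pe Q^{1/2}$. This includes the exceptional points, where $\omega=0$.

By \eqref{preg}, the bound $Q^{-b/2}$ holds if $\Phi_{\alpha_1}$ is replaced by $[p]$ or by $[\vartheta]$. By \eqref{ptheta} and the bound on the integrals, it therefore holds for $\alpha_1=0$. It also holds for the difference of the values of $\widehat v_m$ at $\alpha_1=1$ and $\alpha_1=-1$. The corresponding two frequencies differ by $2c|q_1|$, so at each $\bq$ one of them has modulus at least $cQ$. Together with $\|\omega\widehat v_m\|\pe Q^{1/2}$, this bounds both values.
\end{proof}

We introduce two more weights,
\[
M:=\Gamma+|\omega|,\qquad H:=\sum_{i:\,\alpha_i=0}|q_i|^z .
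\]

\begin{proposition}\label{prop:main}
For every $m$,
\begin{equation}\label{main}
\|M^{\frac12}\widehat v_m\|\pe1,\qquad \|H^{\frac12}\widehat v_m\|\pe1,\qquad \Bigl\|\int|\widehat v_{m+1}|\,dq'\Bigr\|\pe1 .
\end{equation}
In the last bound $q'$ is the relative wave number of two arguments of different species.
\end{proposition}

\begin{proof}
Let $s_0$ be the infimum of the $s\ge0$ such that $\|M^{1/2}\widehat v_m\|\pe\lambda^{-s}$ for every $m$. Then $s_0\le\frac12$. Put $\Lambda=\lambda^{-s_0}$. By the Schwarz inequality and \eqref{transv}, for different species,
\begin{equation}\label{Ltrace}
\Bigl\|\int|\widehat v_{m+1}|\,dq'\Bigr\|\pe\Lambda .
\end{equation}
We show that the first two norms in \eqref{main} are $\pe\Lambda^{z/2}$. Then $s_0\le zs_0/2$, so $s_0=0$ and all three bounds follow.

\emph{Step 1: the weight $H$.} Consider a heat argument with wave number $k$, and restrict to $k_0\le|k|<2k_0$ with $k_0$ dyadic. We must show $k_0^{z/2}\|\widehat v_m\|\pe\Lambda^{z/2}$ there. By Lemma \ref{lem:Gamma} we may assume that $k_0\ge\lambda$ and that $k_0$ is smaller than a fixed constant. Put
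\[
Q:=(k_0/\Lambda)^{1/b}.
\]
Where $\Gamma>Q^{b+1}=(k_0/\Lambda)^z$, the bound follows from Lemma \ref{lem:Gamma}. Where $|\omega|>k_0$, we have $k_0^z\le k_0^{(1+b)/2}\le(M\Gamma)^{1/2}$, since $b\le2$. There the Schwarz inequality gives the bound $\Lambda^{1/2}$.

Let $\Omega$ be the remaining region, on which $\Gamma\le Q^{b+1}$ and $|\omega|\le k_0$. Suppose it is not empty. Then $Q^{b+1}\ge\lambda$, and all wave numbers in $\Omega$ are at most $Q^z\le Q/2$. Let $\widetilde\Omega$ be the set of points of degree $m+1$ obtained from $\Omega$ by replacing $(0,k)$ by the two \emph{new} arguments $(1,q)$ and $(1,k-q)$, with $Q\le q\le2Q$. On $\widetilde\Omega$ we have $\Gamma\asymp Q^b$ and $|\omega|\lesssim k_0$, and there are no exceptional points.

We use \eqref{fock} at degree $m+1$ on $\widetilde\Omega$. The term of $T_4$ which merges the two new arguments is $gk\widehat v_m$. Its norm is of order $k_0Q^{1/2}\|\widehat v_m\|_{\Omega}$. We claim that every other term has norm
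\[
\pe(k_0\Lambda)^{\frac12}=k_0Q^{-\frac b2}=Q^{\frac b2}\Lambda .
\]
\begin{itemize}
\item The term $\omega\widehat v_{m+1}$ is $\pe k_0Q^{-b/2}$ by Lemma \ref{lem:Gamma}, and $E_{m+1}$ is $\pe Q^{b/2}$.
\item The term $T_1$ is $\pe Q\Lambda\le Q^{b/2}\Lambda$ by \eqref{Ltrace}.
\item In $T_2$ the coefficient is $O(Q^z)$ and $\Gamma'\gtrsim Q^b+|q'|^b$. By the Schwarz inequality and \eqref{sum}, the norm is $\pe Q^{z+(1-b)/2}\le Q^{b/2}$.
\item In $T_3$ the condition $|\omega|\lesssim k_0$ confines the fiber to a set of measure $\lesssim k_0$, by \eqref{transv}. By \eqref{H1} the norm is $\pe k_0^{1/2}$.
\item In any other term of $T_4$ the pair contains an old argument, so the fiber has measure $\lesssim Q^z\le Q$. A new argument survives, so $\Gamma'\gtrsim Q^b$. The coefficient $k'$ satisfies $|k'|\lesssim Q$ and $c|k'|\le|\omega|+|\omega'|$, so $k'^2\lesssim k_0^2+QM'$. The norm is therefore $\pe Q^{1/2}(k_0Q^{-b/2}+Q^{1/2}\Lambda)$.
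\end{itemize}
This proves the claim. Hence
\[
k_0^{\frac z2}\|\widehat v_m\|_\Omega\pe k_0^{\frac{z-1}2}Q^{-\frac12}\Lambda^{\frac12}=\Lambda^{\frac z2}.
\]
Summing over the $O(\log\lambda^{-1})$ values of $k_0$ gives $\|H^{1/2}\widehat v_m\|\pe\Lambda^{z/2}$ for every $m$.

\emph{Step 2: the weight $M$.} Now let
\[
\Omega:=\{|\bq|\le1,\ |\omega|\ge\Lambda\Gamma+H\}.
\]
Outside $\Omega$ we have $M\lesssim\Lambda\Gamma+H$, and Lemma \ref{lem:Gamma} and Step 1 give the bound $\Lambda^{z/2}$. On $\Omega$ we have $M\asymp|\omega|$, and there are no exceptional points. So it suffices to bound the norms on $\Omega$ of $M^{-1/2}E_m$ and of the $M^{-1/2}T_i$. The first is $\pe1$.

For $T_1$ we use $q_j^2\lesssim\Gamma\le M/\Lambda$ and \eqref{Ltrace}. The bound is $\Lambda^{1/2}$.

For $T_3$ we integrate $1/M$ over the fiber by \eqref{transv} and use \eqref{H1}. The bound is $1$.

For $T_2$ let $k$ be the wave number of the heat argument. The weight $Z:=\Gamma'+\Lambda^{-2}M'$ satisfies $\|Z^{1/2}\widehat v_{m+1}\|\pe1$. By the Schwarz inequality, the squared norm is $\pe\sup_\Omega k^2M^{-1}\int dq'/Z$. The range $|q'|>2$ contributes $O(1)$, and in the rest no reduction modulo $2\pi$ occurs. If $|\omega|\ge c|k|/2$, we use $Z\gtrsim\lambda+|k|^b+|q'|^b$ and \eqref{sum} to get
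\[
k^2M^{-1}\int dq'/Z\lesssim|k|^{2-b}\lesssim1 .
\]
Otherwise $M'\ge c|k|/2$, and we get
\[
k^2M^{-1}\int dq'/Z\lesssim k^2M^{-1}(\Lambda^{-2}|k|)^{\frac1b-1}=\Lambda^{2-\frac2b}|k|^z/M\le\Lambda .
\]
So the bound for $T_2$ is $\Lambda^{1/2}$.

For $T_4$ let $k$ be the wave number of the merged argument. On the part of the fiber in $\Omega$, the frequency $\omega$ is constant and $|\omega|\gtrsim\lambda+\Lambda|k|^b$. By \eqref{sum}, the integral of $k^2/M$ over it is $\lesssim k^2|\omega|^{1/b-1}$. If $|\omega|\ge c|k|/2$, this is $\lesssim|k|^z\le H'$. Otherwise $M'\ge c|k|/2$, and it is $\lesssim\Lambda^{1/b-1}|k|^{3-b}\lesssim\Lambda^{1/b-1}M'$. So the squared norm is
\[
\lesssim\|H^{\frac12}\widehat v_{m-1}\|^2+\Lambda^{\frac1b-1}\|M^{\frac12}\widehat v_{m-1}\|^2\pe\Lambda^z .
\]
Hence $\|M^{1/2}\widehat v_m\|\pe\Lambda^{z/2}$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

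Here $b=2$. The upper bound is the argument of \cite{BBO}. By \eqref{weak} and the Schwarz inequality, and because $\cJ$ is linear in $p$,
\[
\kappa_N(\lambda)\le\E[\cJ(\lambda-S)^{-1}\cJ]=\E[\tau_0^2]\int\frac{dq}{\lambda+R(q)}\lesssim\lambda^{-\frac12}.
\]

For the lower bound take the second function $u$ in \eqref{examples}. Let $m=2$ and $\alpha_1=\alpha_2=1$. Let $\widehat w$ be the multiple of the indicator of $\{q_1+q_2=0,\ |q_1|\le\sqrt\lambda\}$ with $\|w\|=1$. By \eqref{source}, $|\E[\cJ I(w)]|\asymp\lambda^{1/4}$.

On the support of $\widehat w$, both $\omega$ and the coefficient of the merging term vanish. Only $T_1$ remains in \eqref{defA}, and its norm there is $\pe\sqrt\lambda$ by \eqref{main}. Therefore \eqref{weak} and Proposition \ref{prop:hier} give
\[
(1+\kappa_N(\lambda))^{-\frac12}\lambda^{\frac14}\lesssim\|I(w)\|_{1,\lambda}+|\E[uAI(w)]|\pe\lambda^{\frac12}.
\]
This is the lower bound.

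For the viscosity, note that the local Gibbs mean of $\tau_x-c^2r_x$ has no linear term, and that its quadratic terms involve two different species. By Lemma \ref{lem:BG} and \eqref{main}, $|\E[u\cK]|\pe1$ for all admissible $u$. Taking the first function in \eqref{examples} and the supremum over $f$ gives $\sqrt\lambda\|(\lambda-L^*)^{-1}\cK\|\pe1$. By the reflection $p\to-p$ the same holds for $L$. The resolvent identity gives
\[
|\eta_N(\lambda)-\eta_N(2\lambda)|\le\lambda\|(\lambda-L^*)^{-1}\cK\|\,\|(2\lambda-L)^{-1}\cK\|\pe1 .
\]
We sum over $\lambda,2\lambda,4\lambda,\dots$ up to a fixed small constant, and obtain $\eta_N(\lambda)\pe1$. Positivity follows from \eqref{weak}. \qed

\subsection{Proof of Theorem \ref{thm2}}

We begin with formulas which hold for all $\theta$. Take the first function $u$ in \eqref{examples}, fix $k\ne0$, and put
\[
Y:=\E[u\mathcal E_k],\qquad Y_{\alpha\beta}(q):=N^{-\frac12}\widehat v_2(\alpha,q;\beta,k-q).
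\]
The norm of $Y_{\alpha\beta}$ with any weight is at most the corresponding norm of $\widehat v_2$. By Lemma \ref{lem:BG},
\begin{equation}\label{Yv}
Y=N^{-\frac12}\widehat v_1(0,k)+O_\pe(1).
\end{equation}
Next, $A\mathcal E_k=(e^{-ik}-1)N^{-1/2}\sum_xe^{-ikx}j_0(x)$. Lemma \ref{lem:BG}, \eqref{rule} and \eqref{H1} give $\E[uj_0(x)]\approx\frac g2\sum_\sigma\sigma v_2(\sigma,x;\sigma,x)$. Hence \eqref{weak} with $F=\mathcal E_k$ reads
\begin{equation}\label{first}
\lambda Y-\E[uS\mathcal E_k]-\frac{igk}2\sum_\sigma\sigma\int Y_{\sigma\sigma}\,dq=\sqrt\lambda\,\E[f\mathcal E_k]+O_\pe(|k|).
\end{equation}

Now let $\theta\ge3$ and $f=\mathcal E_{-k}$, so that $\bar C=\sqrt\lambda\,Y$. By \eqref{Yv} and \eqref{main}, $|Y|\pe|k|^{-3/4}$. This is the second assertion.

For the species $(\sigma,\sigma)$ we have $M\gtrsim\lambda+|k|+q^2$. So $\int|Y_{\sigma\sigma}|dq\pe|k|^{-1/4}$ by \eqref{main} and \eqref{sum}. Moreover $|\E[uS\mathcal E_k]|\le\cD(\mathcal E_k)^{1/2}\lesssim R(k)^{1/2}\lesssim|k|^{3/4}$. Thus \eqref{first} gives $\sqrt\lambda\,|\bar C-1|\pe|k|^{3/4}$, which is the first assertion. \qed

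\section{Proof of Theorem \ref{thm3}}

Now $1<b<2$. Put $\lambda:=\nu(k)$ and $K:=|k|^{1/b}$. Then $K^{b+1}+|k|^b\asymp\lambda$, and $N\ge k^{-2}\ge\lambda^{-1}$ for small $k$. We keep the notation of Section 5.7, with an arbitrary $f$ such that $\|f\|\le1$. Note that $|Y|\le\lambda^{-1/2}$.

We evaluate the terms of \eqref{first} up to $o(\sqrt\lambda)$, uniformly in $f$ and $N$. Any quantity which is $O_\pe(|k|^\delta\sqrt\lambda)$ for some $\delta>0$ is negligible in this sense. In particular $O_\pe(|k|)$ is negligible, since $k^2=K^{b-1}K^{b+1}$.

\subsection{The noise term}

We have $S\mathcal E_k=-\frac{R(k)}{2\sqrt\chi}N^{-1/2}\sum_xe^{-ikx}\vartheta(p_x)$. By \eqref{eval}, \eqref{ptheta}, \eqref{Yv} and \eqref{trace},
\begin{equation}\label{noise1}
-\E[uS\mathcal E_k]=\frac{R(k)}{2\chi}Y+O_\pe(|k|^{b-\frac12})=\frac{R(k)}{2\chi}Y+o(\sqrt\lambda).
\end{equation}

\subsection{The equation for two sound modes}

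Fix $\sigma=\pm1$, take $\alpha_1=\alpha_2=\sigma$, and put
\[
R_k(q):=\frac{R(q)+R(k-q)}2,\qquad a(q):=\frac{k}{R_k(q)-i\sigma ck},
\]
\[
w(x,y):=N^{-\frac12}\int a(q)e^{-iqx-i(k-q)y}dq .
\]
Since $|a|\lesssim|k|/(|k|+|q|^b)$, we have
\begin{gather*}
\int|a|\,dq+\|w\|^2\lesssim K,\qquad R_k|a|\le|k|,\qquad \int R_k^{\frac12}|a|\,dq\lesssim|k|,\\
\|\Gamma_2^{\frac12}\widehat w\|^2\pe\lambda K+K^3+k^2 .
\end{gather*}
Because $K^3\lesssim K^{2-b}\lambda$, the quantity $\|\Gamma_2^{1/2}\widehat w\|$ is negligible. This is the essential use of $b<2$.

We apply \eqref{weak} with $F=I(w)$. The terms $\lambda\E[uI(w)]$ and $\sqrt\lambda\,\E[fI(w)]$ are $O(\sqrt{\lambda K})$. In \eqref{hier} the contribution of $T_1$ is $\pe\|\Gamma_2^{1/2}\widehat w\|$ by \eqref{main}. The same bound holds for the effect of reducing $k-q$ modulo $2\pi$, which occurs only for $|q|\asymp1$. Using \eqref{Yv} we obtain
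\begin{equation}\label{A2}
\E[uAI(w)]=-i\sigma k\int a\,(cY_{\sigma\sigma}+gY)\,dq+o(\sqrt\lambda).
\end{equation}

It remains to compute $\E[uSI(w)]$. The second derivative of a one-site density in $\zeta_\sigma$ is $\phi_\sigma^2-1-\E[\phi_\sigma^2\phi_0]\phi_0$. Hence, up to a function of $r$,
\[
I(w)=\frac12\sum_{x\ne y}w(x,y)p_xp_y-\frac{\sigma c}2\sum_{x,y}w(x,y)(r_xp_y+p_xr_y)+C\sum_xw(x,x)\vartheta(p_x)
\]
with a constant $C$. On the third sum $S$ acts as multiplication by $-R(k)$. Its contribution is $O(R(k)K\lambda^{-1/2})=O(K\sqrt\lambda)$. On the second sum $S$ acts by the multiplier $-R$ in the position of the momentum.

On the first sum $S$ acts on the kernel as the generator of two independent walks with rates $\gamma_n$, with the jumps to and from the diagonal deleted. By Minkowski's inequality, the Dirichlet form of $w$ on the deleted edges is $\lesssim(\int R_k^{1/2}|a|dq)^2\lesssim k^2$. In particular the kernels produced by $S$ from the first two sums have norm $O(|k|)$. So, with error $O_\pe(|k|)$, Lemma \ref{lem:BG} replaces $\E[up_xp_y]$ and $\E[ur_xp_y]$ by the corresponding combinations of $v_2$. By \eqref{preg} and the Schwarz inequality, restoring the deleted edges then costs $O(|k|)$.

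The momentum part of $\phi_\sigma$ is $\frac12(\phi_\sigma-\phi_{-\sigma})$. We conclude that
\[
-\E[uSI(w)]=\int a\Bigl(R_kY_{\sigma\sigma}-\frac{R(q)}2Y_{-\sigma,\sigma}-\frac{R(k-q)}2Y_{\sigma,-\sigma}\Bigr)dq+o(\sqrt\lambda).
\]
The last two terms are $O_\pe(|k|)$, by $R_k|a|\le|k|$ and \eqref{main}. Adding \eqref{A2} and using the definition of $a$, we arrive at
\begin{equation}\label{second}
k\int Y_{\sigma\sigma}\,dq=i\sigma gk^2\,Y\int\frac{dq}{R_k-i\sigma ck}+o(\sqrt\lambda).
\end{equation}

\subsection{Conclusion}

We insert \eqref{noise1} and \eqref{second} into \eqref{first}:
\[
\Bigl(\lambda+\frac{R(k)}{2\chi}+\frac{c^2k^2}\chi\int\frac{R_k\,dq}{R_k^2+c^2k^2}\Bigr)Y=\sqrt\lambda\,\E[f\mathcal E_k]+o(\sqrt\lambda).
\]
Substitute $q=(c|k|/D)^{1/b}s$. The mesh in $s$ tends to zero, and the rescaled integrand is $O((1+|s|^b)^{-1})$. So the third term in the bracket is asymptotic to
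\[
\frac{(c|k|)^z}{\pi\chi D^{1/b}}\int_0^\infty\frac{s^b\,ds}{1+s^{2b}}=\frac{(c|k|)^z}{\pi\chi D^{1/b}}\cdot\frac{\pi}{2b\cos\frac\pi{2b}}=C_2|k|^z .
\]
Thus the bracket equals $2\lambda(1+o(1))$. Since $Y=\sqrt\lambda\,\E[f(\lambda-L^*)^{-1}\mathcal E_k]$ and $f$ is arbitrary,
\[
\|2\lambda(\lambda-L^*)^{-1}\mathcal E_k-\mathcal E_k\|\to0 .
\]
By the reflection $p\to-p$, the function $F:=2\lambda(\lambda-L)^{-1}\mathcal E_k$ also satisfies $\|F-\mathcal E_k\|\to0$. Moreover $LF+\lambda F=2\lambda(F-\mathcal E_k)$. Therefore
\[
\|P_tF-e^{-\lambda t}F\|\le\int_0^te^{-\lambda(t-s)}\|LF+\lambda F\|\,ds\le2\|F-\mathcal E_k\|,
\]
which proves \eqref{eigen}.

Finally, the sum in the second assertion is the integral of $C_N(k,t\varepsilon^{-z_*})$ against the discrete Fourier transform of $J(\varepsilon\,\cdot)$. This transform is $O(\varepsilon^{-1}(1+|k|/\varepsilon)^{-2})$, and $|C_N|\le1$. The wave numbers $|k|<N^{-1/2}$ do not contribute as $N\to\infty$. Since $\varepsilon^{-z_*}\nu(\varepsilon s)\to C_*|s|^{z_*}$, the assertion follows from \eqref{eigen} and dominated convergence. \qed

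\appendix

\section{Auxiliary Results}

\begin{lemma}
Let $N\ge\lambda^{-1}$, $\lambda\le s\lesssim1$ and $1<b'\le2$. Then
\begin{align}
\max|F|^2&\le2\|F\|\|\nabla F\|+\lambda\|F\|^2&&\text{for $F$ on $\Z_N$},\label{agmon}\\
\max|F|^2&\lesssim\log(\lambda^{-1})\,(\lambda\|F\|^2+\|\nabla F\|^2)&&\text{for $F$ on $\Z_N^2$},\label{sob}\\
\int\frac{dq}{s+|q|^{b'}}&\lesssim s^{\frac1{b'}-1}.\label{sum}
\end{align}
If $\Tr F$ is the restriction of $F:\Z_N^m\to\mathbb C$ to a diagonal $x_i=x_j$, then
\begin{equation}\label{trace}
\|\Gamma_2^{\frac14}\widehat{\Tr F}\|\lesssim\|\Gamma_2^{\frac12}\widehat F\| .
\end{equation}
If two arguments of different species have wave numbers $q'$ and $k-q'$, and the other arguments are fixed, then
\begin{equation}\label{transv}
\int1_{\{|\omega|\le s\}}\,dq'\lesssim s,\qquad \int\frac{dq'}{\lambda+|\omega|}\lesssim\log\lambda^{-1}.
\end{equation}
\end{lemma}

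\begin{proof}
For \eqref{agmon}, sum the increments of $|F|^2$ starting from a point where $|F|^2\le\|F\|^2/N$. The bound \eqref{sob} follows from Fourier inversion, the Schwarz inequality and $\iint(\lambda+|\bq|^2)^{-1}d\bq\lesssim\log\lambda^{-1}$. For \eqref{sum}, compare the sum with an integral; the term $q=0$ is $(Ns)^{-1}\le1$.

The Fourier transform of $\Tr F$ is the integral of $\widehat F$ over the relative wave number $q'$. The weight at the split point is $\gtrsim\Gamma_2+q'^2$. So \eqref{trace} follows from the Schwarz inequality and \eqref{sum} with $b'=2$.

Finally, for different species $\omega$ is a piecewise affine function of $q'$ with at most two pieces, and its slope has modulus at least $c$. Since the mesh is at most $2\pi\lambda$, this gives \eqref{transv}.
\end{proof}

For functions of more variables, \eqref{agmon} and \eqref{sob} are applied with the remaining variables fixed and then summed over them.

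\end{document}
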